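\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\FF{\mathbf F}
\def\MM{\mathbf M}
\def\CC{\mathcal C}
\def\TT{\mathcal T}
\def\NN{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\newcommand\res{\mathop{\hbox{\vrule height 7pt width .3pt depth 0pt \vrule height .3pt width 5pt depth 0pt}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Anisotropic minimizers modulo two]{Optimal regularity for the unoriented anisotropic Plateau problem near the area}
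\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $d$-dimensional flat chains modulo $2$ in $\R^n$ which minimize an anisotropic energy, in any dimension and codimension. For every integrand in a $C^3$ neighborhood of the area, we prove that the singular set is $(d-2)$-rectifiable with locally finite Minkowski content, that the second fundamental form is locally square integrable, and that almost every singular point has a unique tangent cone, which is a union of planes. All the bounds depend only on $n$ and $d$. The dimension $d-2$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The existence theory for the anisotropic Plateau problem is by now well developed. Minimizers have been found among flat chains and sets \cite{Almgren68,DDG20}, and De Rosa \cite{DeRosa} has shown that, in suitable classes of varifolds, minimizing sequences with a density lower bound have rectifiable limits. His argument rests on the anisotropic version \cite{DDG18} of Allard's rectifiability theorem \cite{Allard}. More recently, the Michael--Simon inequality \cite{DP,FT,DGPR} and Allard's regularity theorem \cite{DFT} have been extended to large classes of integrands.

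Much less is known about singularities. In codimension one, Almgren, Schoen and Simon \cite{SSA} proved that the singular set of a $d$-dimensional minimizer is $\H^{d-2}$-negligible. In higher codimension, the best general result recorded in \cite{Lectures} is Almgren's theorem that it is $\H^d$-negligible. That theorem covers flat chains modulo $2$, the standard model for unoriented surfaces \cite{Almgren68}.

For the area, the theory of chains modulo $2$ is far more precise. Federer \cite{Federer70} bounded the dimension of the singular set by $d-2$, and Simon \cite{Simon93,Simon95} proved its rectifiability. Minkowski content estimates come from the work of Naber and Valtorta \cite{NV}, and Lihn \cite{Lihn} has recently obtained an $L^2$ bound for the second fundamental form. All these proofs use the monotonicity formula, which is special to the area and its linear images \cite{Allardratio}.

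For an integrand $\e$-close to the area, a compactness argument as in \cite[Part II]{SSA} gives the dimension bound $d-2+o(1)$ as $\e\to0$. The loss is inherent in that argument. The mass ratio may increase by $o(1)$ at each dyadic scale, and for a fixed integrand these errors are not summable. Thus compactness does not exclude a fractal singular set of dimension slightly larger than $d-2$, and it says nothing about rectifiability or tangent cones.

Our main result, Theorem \ref{main}, removes this loss. The dimension bound, the rectifiability, the Minkowski estimate and the $L^2$ curvature estimate all hold on a full $C^3$ neighborhood of the area, in every dimension and codimension. Moreover, tangent cones exist and are unique at almost every singular point.

The main step is Theorem \ref{neck}. It concerns regions, called necks, where the minimizer looks at many scales like a union of planes meeting along a $(d-2)$-dimensional spine. On each sheet, the scale invariant curvature is bounded by a \emph{small} multiple of an average of the same quantity over nearby points and scales. This follows from a Liouville theorem and the Hahn--Banach theorem. Integrating along the spine, we find that the curvature is summable over all scales. Summability keeps the spine from turning, and it also keeps the mass ratio from creeping upwards (Lemma \ref{creep}). These two facts take over the role of the monotonicity formula in the covering argument.

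The covering scheme follows the quantitative stratification of Cheeger and Naber \cite{CN} and the neck decompositions of Jiang and Naber \cite{JN} and of Naber and Valtorta \cite{NV}. Lihn \cite{Lihn} uses a decomposition of this kind for the area modulo $2$. What is new here is the estimate in the necks, and the way it controls the mass ratio.

\section{Notation and main result}

Throughout, $2\le d<n$ and $\ell:=d-2$. We write $B_r(x)$ for open balls, $B_r:=B_r(0)$, and $E_{x,r}:=(E-x)/r$ for $E\subseteq\R^n$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $d$.

\subsection{Integrands and minimizers}
Let $G$ be the Grassmannian of unoriented $d$-planes in $\R^n$. An \emph{integrand} is a positive function $F\in C^3(B_4\times G)$. The area corresponds to $F\equiv1$.

We refer to \cite{Fleming} and \cite[4.2.26]{FedererBook} for flat chains modulo $2$. A rectifiable $d$-chain $T$ modulo $2$ is given by a $d$-rectifiable set $M_T$ with multiplicity one. Its mass is $\MM(T)=\H^d(M_T)$, and its energy in an open set $U$ is
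\[
\FF(T,U):=\int_{M_T\cap U}F(x,T_xM_T)\,d\H^d(x).
\]

\begin{definition}
Let $T$ have locally finite mass and no boundary in $B_4$. We say that $T$ is \emph{$F$-minimizing} in $B_4$ if $\FF(T,U)\le\FF(T+\partial S,U)$ for every open $U\subset\subset B_4$ and every $(d+1)$-chain $S$ modulo $2$ supported in $U$, with $S$ and $\partial S$ of finite mass.
\end{definition}

We always write $M:=\spt T$. By Lemma \ref{mass} below, $M$ and $M_T$ agree up to an $\H^d$-null set.

\subsection{Singular set and regularity scale}
A point of $M$ is \emph{regular} if $M$ is an embedded $C^2$ submanifold near it. The other points form the set $\sing M$. We denote by $A$ the second fundamental form of the regular part. The \emph{regularity scale} at $x\in M\cap B_3$ is
\[
\varrho(x):=\sup\{r\in(0,1]:\ M\cap B_r(x)\text{ is regular and }|A|\le 1/r\text{ on it}\},
\]
with $\varrho=0$ on $\sing M$. We set $S_s:=\{x\in M\cap B_3:\varrho(x)\le s\}$.

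\subsection{The main result}

\begin{theorem}\label{main}
There exist $\e=\e(n,d)>0$ and $C=C(n,d)$ with the following property. Assume that
\begin{equation}\label{close}
\|F-1\|_{C^3(B_4\times G)}\le\e,
\end{equation}
and let $T$ be an $F$-minimizing $d$-chain modulo $2$ in $B_4$. Then:
\begin{itemize}
\item[(a)] for every $s\in(0,1)$, the set $S_s\cap B_1$ is covered by at most $Cs^{2-d}$ balls of radius $s$; in particular $\H^{d-2}(\sing M\cap B_1)\le C$;
\item[(b)] $\sing M$ is $(d-2)$-rectifiable;
\item[(c)] $\int_{M\cap B_1}|A|^2\,d\H^d\le C$;
\item[(d)] for $\H^{d-2}$-a.e. $x\in\sing M$, the measures $\H^d\res M_{x,r}$ converge, as $r\to0$, to $\H^d\res Z_x$. Here $Z_x$ is a union of at least two $d$-planes, any two of which meet exactly along the same $(d-2)$-plane.
\end{itemize}
\end{theorem}

\begin{remark}
No bound on the mass of $T$ is assumed. If $n\ge d+2$, the dimension $d-2$ is attained already for the area, by the product of $\R^{d-2}$ with two orthogonal $2$-planes in $\R^4$. If $d=2$, the singular points are isolated and (d) holds at each of them.
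\end{remark}

\begin{remark}
Condition \eqref{close} is preserved under blow-up, so the theorem localizes. In charts, it applies to integrands $C^3$-close to the area of a smooth Riemannian metric. By interpolation, it also applies to integrands which are $C^0$-close to the area, in terms of a given $C^4$ bound.
\end{remark}

\textbf{Open questions.} Closeness to the area is essential to our proof. We do not answer the question, raised in \cite{Lectures}, whether minimizing hypersurfaces of a general elliptic integrand can have singular sets of dimension strictly between $d-3$ and $d-2$. Nor do we treat the sharp bound $d-7$ for hypersurfaces near the area. Our argument uses that the cross-sections of the relevant cones are flat.

\section{Preliminary results}

We start with mass bounds. The upper bound exploits the finiteness of the coefficient group. Estimates of this kind are known (compare \cite{Morgan86}), and we include a proof for completeness.

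\begin{lemma}\label{mass}
If $1/2\le F\le2$, $T$ is $F$-minimizing and $B_{2r}(x)\subseteq B_4$, then $\MM(T\res B_r(x))\le Cr^d$. If moreover $x\in M$, then $\MM(T\res B_r(x))\ge cr^d$.
\end{lemma}

\begin{proof}
Rescale to $x=0$, $r=1$, and set $m(t):=\MM(T\res B_t)$. For a.e. $t$ we have $\MM(\partial(T\res B_t))\le m'(t)$. The isoperimetric inequality and minimality give $m\le C(m')^{d/(d-1)}$, and the lower bound follows by integration.

Now let $t\in(1,2)$ and $\rho\in(0,1]$. By the deformation theorem, $T\res B_t=P+R+\partial S$, where $\MM(R)\le C\rho\,m'(t)$ and $P$ is a sum of $d$-faces, lying in $B_C$, of a grid of size $\rho$. Each face is counted at most once, so $\MM(P)\le C\rho^{d-n}$. We project this identity onto $\overline B_t$ and use minimality to get
\[
m(t)\le C\big(\rho\,m'(t)+\rho^{d-n}\big).
\]
Suppose $m(1)>2C$. The choice $\rho=1$ shows that $m'>1$ a.e. in $(1,2)$. The choice $\rho=(m')^{-1/(n-d+1)}$ then gives $m'\ge c\,m^{1+1/(n-d)}$. Integrating over $(1,2)$, we obtain $m(1)^{-1/(n-d)}\ge c$.
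\end{proof}

We use Almgren's regularity theorem in the following form; see \cite{Almgren68} and \cite[5.3.14, 5.3.21]{FedererBook}. Its constants depend on the integrand only through ellipticity and $C^3$ bounds, which are uniform near the area. The $C^{2,1/2}$ bound follows from the $C^{1,\alpha}$ bound by Schauder theory.

\begin{theorem}\label{epsreg}
There is $\eta=\eta(n,d)>0$ with the following property. Let $T$ be $F$-minimizing in $D:=B^d_2\times B^{n-d}_2$, with $\|F-1\|_{C^3}\le\eta$. Assume that $M\cap D\subseteq B_2^d\times B_\eta^{n-d}$, that $T\res D$ projects onto the disk $B_2^d$ with multiplicity one modulo $2$, and that $\H^d(M\cap D)\le\H^d(B_2^d)+\eta$. Then, over $B^d_\eta$, the set $M\cap D$ is the graph of a function with $C^{2,1/2}$ norm at most $C$.
\end{theorem}

From now on $F$ satisfies \eqref{close} and $T$ is $F$-minimizing in $B_4$. The number $\e$ is chosen after all the other parameters. We consider only balls with center in $B_3$ and radius at most $\sqrt\e$. The symbol $\omega(t)$ denotes a quantity tending to $0$ as $t\to0$, uniformly with respect to $F$, $T$ and the balls involved. It may depend on parameters which have already been fixed.

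Let $\CC$ be the family of supports of area minimizing $d$-cycles modulo $2$ in $\R^n$, including the empty set.

\begin{lemma}\label{compact}
Let $F_j$, $T_j$ satisfy the above assumptions with $\e_j\to0$, and let $x_j\in B_3$, $r_j\le\sqrt{\e_j}$. Up to a subsequence, the sets $M^j:=(M_j)_{x_j,r_j}$ converge to some $N\in\CC$ in the following sense:
\begin{itemize}
\item $\H^d\res M^j\rightharpoonup\H^d\res N$;
\item $M^j\to N$ locally in the Hausdorff sense;
\item near each regular point of $N$, the set $M^j$ is a single graph over $N$, bounded in $C^{2,1/2}$ and tending to zero in $C^2$.
\end{itemize}
The family $\CC$ is compact for the same convergence.
\end{lemma}

\begin{proof}
By Lemma \ref{mass}, a subsequence of the rescaled chains converges in the local flat topology. The rescaled integrands tend to $1$ in $C^3_{\rm loc}$. The usual comparison argument \cite[Theorem 34.5]{SimonLN}, which applies equally modulo $2$, shows that the limit is area minimizing and that the mass measures converge. Hausdorff convergence follows from the lower mass bound. Near a regular point of $N$, Theorem \ref{epsreg} applies at a small fixed scale. The proof for $\CC$ is the same.
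\end{proof}

Each $N\in\CC$ defines a stationary varifold of multiplicity one. Its regular part is real analytic, and $\dim\sing N\le d-2$ by \cite{Federer70}.

Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi'<0$ on $(0,1)$, $\chi=0$ on $[1,\infty)$ and $\int_{\R^d}\chi(|p|)\,dp=1$. Set
\[
\Theta(x,r):=r^{-d}\int_M\chi(|p-x|/r)\,d\H^d(p),
\]
and define $\Theta_N$ in the same way for $N\in\CC$. This is a weighted average of mass ratios, and it is continuous under the convergence of Lemma \ref{compact}. By the monotonicity formula, $\Theta_N(x,r)$ is nondecreasing in $r$ and tends to the density $\theta_N(x)$ as $r\to0$. If $\Theta_N(x,r/2)\ge\Theta_N(x,r)$, then in $B_r(x)$ the set $N$ coincides with a translate of its tangent cone at $x$. For $M$ itself, Lemma \ref{compact} gives only the following: for each fixed $\rho\in(0,1)$,
\begin{equation}\label{almost}
\Theta(x,r')\le\Theta(x,r)+\omega(\e)\qquad\text{if }\rho r\le r'\le r.
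\end{equation}

A \emph{cylinder} is a cone $Z\in\CC$ which is not a plane and is invariant under translations along an $\ell$-dimensional subspace $V$, its \emph{spine}. Since $\dim\sing Z\le\ell$, the link of the cross-section of $Z$ is a compact embedded geodesic $1$-manifold. Hence
\[
Z=P_1\cup\dots\cup P_k,\qquad 2\le k\le C,
\]
where the $P_m$ are $d$-planes meeting pairwise exactly in $V$. The set of cylinders is compact. Planes cannot merge in a limit, because limits have multiplicity one. It follows that
\begin{equation}\label{transverse}
\dist(v,V)\le C\max_m\dist(v,P_m)\qquad\text{for all }v\in\R^n.
\end{equation}

\begin{definition}
The pair $(x,r)$ is a \emph{$\delta$-neck} with model the cylinder $Z$ if, inside $B_{1/\delta}$, each of the sets $M_{x,r}$ and $Z$ lies within distance $\delta$ of the other.
\end{definition}

Whenever $\delta$-necks appear, we assume $\e\le\delta$.

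\begin{lemma}\label{necks}
Fix $R\ge1$, and let $(x,r)$ be a $\delta$-neck whose model $Z$ has $k$ planes and spine $V$. If $\delta$ is small, the following hold.
\begin{itemize}
\item[(i)] In $B_R\cap\{\dist(\cdot,V)\ge1/R\}$, the set $M_{x,r}$ consists of $k$ graphs over the planes of $Z$. They have $C^2$ norm at most $\omega(\delta)$ and bounded $C^{2,1/2}$ norm. At the corresponding points of $M$ we have $\varrho\ge c(R)r$.
\item[(ii)] $\Theta(p,t)\le k+\omega(\delta)$ for $p\in B_{Rr}(x)$ and $r/R\le t\le Rr$.
\item[(iii)] Let $(x',r')$ be another $\delta$-neck, with $|x'-x|\le Rr$ and $r/R\le r'\le Rr$. Then the planes and the spine of its model are $\omega(\delta)$-close to those of $Z$, and $\dist(x'-x,V)\le\omega(\delta)r$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\delta\to0$, the sets $M_{x,r}$ subconverge to a cylinder in the sense of Lemma \ref{compact}. All three statements follow, since a cylinder determines its planes and its spine.
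\end{proof}

\section{A curvature estimate along necks}\label{sec:neck}

In this section $0<\e\le\delta\le\sigma$, where $\sigma$ is a small dimensional constant. We write points as $(z,y)\in\R^{n-\ell}\times\R^\ell$. We assume, after an isometric change of coordinates, that $(0,r_0)$ is a $\delta$-neck whose model has spine $V_0:=\{0\}\times\R^\ell$.

A \emph{scale} is a number $2^jr_0$ with $j\in\Z$. Let $Q_0:=[-r_0/2,r_0/2)^\ell$. A dyadic subcube $Q$ of $Q_0$ has side $r_Q$, midpoint $y_Q$, measure $|Q|=r_Q^\ell$ and parent $\widehat Q$. If $\ell=0$, then $\R^\ell$ is a point of measure one, and there is one cube for each scale $r\le r_0$.

We define inductively a tree $\TT$ of cubes, and points $z_Q$ for $Q\in\TT$. We start with $Q_0\in\TT$ and $z_{Q_0}=0$. Suppose that $\widehat Q\in\TT$. A \emph{center} for $Q$ is a point $(z,y_Q)$ such that $|z-z_{\widehat Q}|\le r_Q$ and $((z,y_Q),r_Q)$ is a $\delta$-neck. There are three cases.
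\begin{itemize}
\item Some center has a model whose spine $V$ satisfies $|V-V_0|\le\sigma$, where subspaces are identified with orthogonal projections. We put $Q$ in $\TT$ and choose such a center $(z_Q,y_Q)$, with $z_Q=0$ if possible.
\item There is a center, but none as above. We call $Q$ \emph{tilted}.
\item There is no center. We call $Q$ \emph{broken}.
\end{itemize}
Tilted and broken cubes are the \emph{stopping cubes}. They are pairwise disjoint.

Let $\NN$ be the set of pairs $(y,r)$ such that $r$ is a scale and $y$ lies in a cube $Q\in\TT$ of side $r$. For such a pair we put $z(y,r):=z_Q$.

For $\sigma$ small, Lemma \ref{necks}(iii) gives
\begin{equation}\label{parent}
|z_Q-z_{\widehat Q}|\le r_Q/8\qquad\text{for }Q\in\TT\setminus\{Q_0\}.
\end{equation}
We claim that $|z_Q-z_{Q'}|\le r_Q$ for adjacent cubes $Q,Q'\in\TT$ of equal side. Indeed, by induction on the generation we have $|z_Q-z_{Q'}|\le4r_Q$, and Lemma \ref{necks}(iii) improves this to $\omega(\sigma)r_Q$. Passing to ancestors which are equal or adjacent, we deduce
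\begin{equation}\label{lip}
|z(y,r)-z(y',r')|\le C\big(r+r'+|y-y'|\big)\qquad\text{for }(y,r),(y',r')\in\NN.
\end{equation}

For $(y,r)\in\NN$ we define
\[
W(y,r):=M\cap\big\{(z,y'):\ |y'-y|_\infty\le r,\ \ r/2\le|z-z(y,r)|\le4r\big\},
\]
and
\[
\kappa(y,r):=r\sup_{W(y,r)}|A|,\qquad K(y):=\sum_{r:\,(y,r)\in\NN}\kappa(y,r).
\]
We set $\kappa=0$ outside $\NN$. By Lemma \ref{necks}, for $\sigma$ small:
\begin{itemize}
\item[(W1)] $\kappa\le\omega(\delta)$, and $\varrho\ge cr$ on $W(y,r)$.
\item[(W2)] $W(y,r)$ consists of $k$ connected \emph{sheets}, one for each plane of the model. Each has intrinsic diameter at most $Cr$, so its tangent plane oscillates by at most $C\kappa(y,r)$.
\item[(W3)] If $(y,r/2)\in\NN$, each sheet of $W(y,r)$ meets exactly one sheet of $W(y,r/2)$, and this correspondence is a bijection.
\end{itemize}

\begin{theorem}\label{neck}
There is $\sigma=\sigma(n,d)>0$ such that, for $\e\le\delta\le\sigma$,
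\begin{equation}\label{carleson}
\int_{Q_0}K(y)\,dy\le\omega(\delta)|Q_0|
\end{equation}
and
\begin{equation}\label{tilted}
\sum_{Q\text{ tilted}}|Q|\le\omega(\delta)|Q_0|.
\end{equation}
\end{theorem}

We first prove a lemma on harmonic functions. Let $\Omega:=(\R^2\setminus\{0\})\times\R^\ell$, with points $(w,y)$, and let
\[
R(y,r):=\{(w,y'):\ |y'-y|_\infty\le r,\ \ r/2\le|w|\le4r\}.
\]
For a map $u$ with values in $\R^{n-d}$ we put $k_u(y,r):=r\sup_{R(y,r)}|D^2u|$.

\begin{lemma}\label{linear}
There exist finitely many pairs $(y_i,r_i)\in\R^\ell\times2^{\Z}$, weights $\lambda_i\ge0$ with $\sum_i\lambda_i\le1/4$, and an open set $U\subset\subset\Omega$ containing $R(0,1)$ and all the $R(y_i,r_i)$, such that
\[
k_u(0,1)\le\sum_i\lambda_i\,k_u(y_i,r_i)
\]
for every harmonic map $u:U\to\R^{n-d}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that for every $\tau>0$ there is a finite family $I_\tau$ of pairs such that
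\begin{equation}\label{maxform}
k_u(0,1)\le\tau\max_{(y,r)\in I_\tau}k_u(y,r)
\end{equation}
whenever $u$ is harmonic near all the regions involved.

Suppose not. Choose finite families whose regions cover $U_j:=\{1/j<|w|<j,\ |y|<j\}$. We find harmonic maps $u_j$ with $k_{u_j}(0,1)=1$ and $|D^2u_j|\le4/(\tau|w|)$ on $U_j$. After subtracting affine maps, a subsequence converges locally smoothly to a harmonic map $u$ on $\Omega$, with
\[
k_u(0,1)=1,\qquad|D^2u|\le\frac4{\tau|w|}.
\]
Integrating twice in the radial direction, we see that $u$ is locally bounded near $\{w=0\}$. This set has codimension two, so $u$ extends harmonically to $\R^d$. The averages of $1/|w|$ over large balls tend to zero. By the mean value property $D^2u\equiv0$, a contradiction.

\emph{Step 2.} Fix a finite family $I_0$ whose regions cover a neighborhood of $R(0,1)$. By interior estimates, $\sum_{I_0}k_u$ controls $D^3u$ near $R(0,1)$. Hence there are finitely many linear functionals $\Lambda_1,\dots,\Lambda_J$, given by the components of $D^2u$ at the points of a fine net of $R(0,1)$, such that $|\Lambda_mu|\le k_u(0,1)$ and
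\begin{equation}\label{net}
k_u(0,1)\le\sum_{m=1}^J|\Lambda_mu|+\frac1{8\,\#I_0}\sum_{(y,r)\in I_0}k_u(y,r).
\end{equation}
Take $\tau:=1/(8J)$, and let $U$ contain all the regions of $I_0$ and $I_\tau$.

Consider the linear map $u\mapsto(rD^2u|_{R(y,r)})_{(y,r)\in I_\tau}$. It takes values in a finite sum of spaces of continuous functions, which we endow with the maximum norm. By \eqref{maxform}, $\Lambda_m$ defines a functional of norm at most $\tau$ on its image. By the Hahn--Banach and Riesz theorems, this functional is represented by measures on the regions $R(y,r)$, of total variation at most $\tau$ altogether. Thus $|\Lambda_mu|$ is bounded by a combination of the numbers $k_u(y,r)$, $(y,r)\in I_\tau$, with nonnegative weights of sum at most $\tau$. Inserting this in \eqref{net} proves the lemma.
\end{proof}

Fix a set $U'=\{1/j<|w|<j,\ |y|<j\}$ containing $\overline U$. Fix also a finite family $I'$ of pairs such that the interiors of the corresponding regions cover $\overline{U'}$. Choose $H\ge2$ so that all the pairs $(y',r')$ in Lemma \ref{linear} and in $I'$ satisfy $|y'|_\infty\le H$ and $1/H\le r'\le H$.

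We call $(y,r)\in\NN$ \emph{interior} if $(y',r')\in\NN$ for every $y'$ with $|y'-y|_\infty\le Hr$ and every scale $r'\in[r/H,Hr]$.

\begin{lemma}\label{nonlinear}
If $\sigma$ is small enough, every interior pair $(y,r)$ satisfies
\begin{equation}\label{submean}
\kappa(y,r)\le\sum_i\lambda_i\,\kappa(y+ry_i,rr_i)+\frac14D(y,r),
\end{equation}
where
\[
D(y,r):=r+\frac1{\#I'}\sum_{(y',r')\in I'}\kappa(y+ry',rr').
\]
\end{lemma}

\begin{proof}
Suppose that \eqref{submean} fails along a sequence with $\sigma_j\to0$, so that also $\delta_j,\e_j\to0$. Let $D_j>0$ be the corresponding values of $D$. Translate $(z(y,r),y)$ to the origin and rescale by $r$. Up to a subsequence, the surfaces converge to a cylinder $P_1\cup\dots\cup P_k$ with spine $V_0$. By \eqref{lip} and Lemma \ref{necks}(iii), the rescaled centers of all the pairs in \eqref{submean} approach $V_0$. Hence, if we identify $P_m\setminus V_0$ with $\Omega$, the $m$-th sheet of each rescaled set $W(y+ry',rr')$ converges to $R(y',r')$.

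Let $u_j$ be the graph function of the $m$-th sheet over $U'$. Then $u_j\to0$ in $C^2$, with bounded $C^{2,1/2}$ norm. The norm of the second fundamental form of its graph is $(1+o(1))|D^2u_j|$. By the choice of $I'$, we have $|D^2u_j|\le CD_j$ on $U'$. So there are affine maps $l_j$ such that $(u_j-l_j)/D_j$ is bounded in $C^2(U')$.

The Euler--Lagrange system of the rescaled integrand has the form
\[
a_j:D^2u_j=b_j .
\]
The coefficients $a_j$ are bounded in $C^{1/2}$ and converge uniformly to those of the Laplacian. Every term of $b_j$ contains a derivative of the rescaled integrand in the space variable. Therefore $\|b_j\|_{C^{1/2}}\le C\e_jr\le C\e_jD_j$.

By the Schauder estimates, a subsequence of $(u_j-l_j)/D_j$ converges in $C^2(\overline U)$ to a harmonic map $v_m$. Consequently, for $(y',r')=(0,1)$ and for each $(y',r')=(y_i,r_i)$,
\[
\frac{\kappa(y+ry',rr')}{D_j}\longrightarrow\max_mk_{v_m}(y',r').
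\]
Divide the negation of \eqref{submean} by $D_j$ and pass to the limit. For the index $m$ which maximizes $k_{v_m}(0,1)$, we obtain
\[
k_{v_m}(0,1)\ge\sum_i\lambda_ik_{v_m}(y_i,r_i)+\frac14.
\]
This contradicts Lemma \ref{linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
Fix $\sigma$ as in Lemma \ref{nonlinear} and a scale $r_*\le r_0$. Set
\[
X:=\sum_{r_*\le r\le r_0}\int\kappa(y,r)\,dy<\infty .
\]
Call $(y,r)\in\NN$, with $r\ge r_*$, \emph{exceptional} if it is not interior or if $r<Hr_*$. We claim that
\begin{equation}\label{except}
\sum_r\big|\{y:(y,r)\text{ is exceptional}\}\big|\le C|Q_0|.
\end{equation}

The scales with $r<Hr_*$ or $r>r_0/H$ are bounded in number. The pairs with $y$ within distance $Hr$ of $\partial Q_0$ contribute a geometric series with sum at most $C|Q_0|$. For any other exceptional pair, some $(y',r')\notin\NN$ with $|y'-y|_\infty\le Hr$ and $r'\ge r/H$ has $y'\in Q_0$ and $r'\le r_0$. Then $y'$ lies in a stopping cube $P$ with $r_P\ge r'\ge r/H$. Moreover, either $r>r_P$ or $y\notin P$, because $(y,r)\in\NN$.

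Fix $P$. The case $r>r_P$ involves a bounded number of scales, each contributing at most $C|P|$. In the other case $y$ is within distance $Hr$ of $\partial P$, and the sum over $r\le r_P$ is again at most $C|P|$. Since the stopping cubes are disjoint, \eqref{except} follows.

We integrate \eqref{submean} in $y$ over the non-exceptional pairs and sum over $r$. Since Lebesgue measure is translation invariant, the right hand side contributes at most $X/2+r_0|Q_0|$. On exceptional pairs we use (W1) and \eqref{except}. We get
\[
X\le\tfrac12X+r_0|Q_0|+\omega(\delta)|Q_0|.
\]
As $r_0\le\sqrt\e\le\sqrt\delta$, letting $r_*\to0$ proves \eqref{carleson}.

Now let $Q$ be tilted, let $V$ be the spine of a model at a center for $Q$, and let $y\in Q$. Start from any plane $P_m$ of the model at $Q_0$. Using (W2) and (W3), follow the corresponding sheet of $W(y,r)$ from $r=r_0$ down to $r=2r_Q$. The tangent planes of the last sheet differ from $P_m$ by at most $\omega(\delta)+CK(y)$. By Lemma \ref{necks}, they are also $\omega(\delta)$-close to a plane containing $V$. This holds for every $m$, so \eqref{transverse} gives
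\[
\sigma<|V-V_0|\le\omega(\delta)+CK(y).
\]
For $\delta$ small we conclude that $K\ge c\sigma$ on every tilted cube. Then \eqref{tilted} follows from \eqref{carleson}.
\end{proof}

We end this section by describing how the tree covers $M$. Let $\Gamma$ be the set of $y\in Q_0$ which lie in no stopping cube. By \eqref{parent} and \eqref{lip}, the function $f(y):=\lim_{r\to0}z(y,r)$ is Lipschitz on $\Gamma$, and
\begin{equation}\label{fz}
|f(y)-z(y,r)|\le r/8 .
\end{equation}
To each stopping cube $Q$ we associate the ball $B^Q$ with center $(z_{\widehat Q},y_Q)$ and radius $nr_Q$.

Let $p=(z,y)\in M\cap B_{r_0/2}$. Suppose that $y\in Q\in\TT$ and $|z-z_Q|\le2r_Q$, as is the case for $Q=Q_0$. Let $Q'$ be the child of $Q$ containing $y$. Then at least one of the following holds:
\begin{itemize}
\item[(C1)] $|z-z_Q|\ge r_Q/2$, and so $p\in W(y',r_Q)$ for every $y'\in Q$;
\item[(C2)] $Q'$ is a stopping cube and $p\in B^{Q'}$;
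\item[(C3)] $Q'\in\TT$ and $|z-z_{Q'}|\le2r_{Q'}$.
\end{itemize}
If (C3) occurs at every generation, then $p$ lies on the graph of $f$.

\section{Proof of Theorem \ref{main}}

We first fix some constants. Put $C_1:=(8n)^\ell$. Choose $\delta$ so small that the right hand side of \eqref{tilted} is at most $|Q_0|/(4C_1)$, and that the finitely many uses of Lemma \ref{necks} below are allowed. Let $\delta_1:=c_1\delta$, where $c_1=c_1(n)$ is small, and let $L:=16/\delta_1$. For a ball $B=B_r(x)$ we define
\[
\Theta^*(B):=\sup_{p\in\overline B_{2r}(x)}\Theta(p,Lr).
\]
By Lemma \ref{mass}, $0\le\Theta^*\le\Lambda$ for some $\Lambda=\Lambda(n,d)$.

We say that $B_{r'}(x')$ is a \emph{sub-ball} of $B$ if it meets $B$ and $r'\le r/4$. In this case $\overline B_{2r'}(x')\subseteq\overline B_{2r}(x)$.

\subsection{Proof of Theorem \ref{main}: a dichotomy}

\begin{lemma}\label{dichotomy}
There are $\gamma,\rho\in(0,1)$, depending only on $n$ and $d$, such that for $\e$ small every ball $B=B_r(x)$ satisfies at least one of the following.
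\begin{itemize}
\item[(i)] There is $x'\in\overline B_{2r}(x)$ such that $(x',8r)$ is a $\delta_1$-neck.
\item[(ii)] There are at most $1/\rho$ sub-balls $B_i$, with radii $r_i\ge\rho r$, such that $\varrho\ge\rho r$ on $(M\cap B)\setminus\bigcup_iB_i$. Those which do not satisfy $\Theta^*(B_i)\le\Theta^*(B)-\gamma$ have
\[
\sum r_i^\ell\le\frac{r^\ell}{4C_1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the statement fails along a sequence with $\gamma_j,\rho_j,\e_j\to0$. Rescale the balls to $B_1$, and let $N\in\CC$ be a limit. The numbers $\Theta^*(B)$ converge to $\theta^*:=\max_{\overline B_2}\Theta_N(\cdot,L)$. Consider the compact set
\[
Y:=\{p\in\overline B_1\cap\sing N:\ \theta_N(p)\ge\theta^*\}.
\]
For $p\in Y$ we have $\theta_N(p)=\Theta_N(p,L)$. So $N$ is a cone with vertex $p$ in $B_L(p)$.

Assume first that $Y$ contains $\ell+1$ affinely independent points $p_0,\dots,p_\ell$. At almost every $q\in N\cap B_1(p_0)$, all the vectors $q-p_i$ are tangent to $N$, and hence so are the vectors $p_i-p_0$. The tangent cone at $p_0$ is therefore invariant along an $\ell$-dimensional subspace. It is not a plane, since $p_0$ is singular. Thus $N$ coincides with a translated cylinder in $B_L(p_0)$, and (i) holds for large $j$.

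Otherwise $\H^\ell(Y)=0$. Cover $Y$ by finitely many sub-balls of $B_1$ with $\sum r_i^\ell\le1/(4C_1)$. At any other point $p\in\overline B_1\cap\sing N$ we have $\theta_N(p)<\theta^*$. By the continuity and the monotonicity of $\Theta_N$, there is $t\in(0,1/4]$ with
\[
\max_{\overline B_{2t}(p)}\Theta_N(\cdot,Lt)<\theta^*.
\]
Finitely many such balls $B_t(p)$ complete a cover of $\overline B_1\cap\sing N$. The uncovered part of $N\cap\overline B_1$ is compact and regular. By Lemma \ref{compact}, (ii) holds for large $j$ with these balls. Both cases give a contradiction.
\end{proof}

Suppose that (i) holds. We apply Section \ref{sec:neck} with origin at $x'$ and $r_0:=8r$, so that $B\subseteq B_{r_0/2}$. If $c_1$ is small, all the cubes of side at least $r/(4n)$ belong to $\TT$, with $z_Q=0$. Hence every ball $B^Q$ which meets $B$ is a sub-ball of $B$. We discard the others. Since the stopping cubes are disjoint,
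\begin{equation}\label{sumstop}
\sum_Q(nr_Q)^\ell\le C_1r^\ell .
\end{equation}

We also note that
\begin{equation}\label{broken}
\text{if $Q$ is broken, then $B^Q$ satisfies (ii).}
\end{equation}
Indeed, suppose that $B^Q$ satisfies (i) at a point $x''$, with spine $V''$. By Lemma \ref{necks}(iii), the affine space $x''+V''$ is close to the spine of the neck at $\widehat Q$. So it contains a point $(z,y_Q)$ with $|z-z_{\widehat Q}|\le r_Q$, at distance at most $Cr_Q$ from $x''$. For $c_1$ small this point is a center for $Q$, a contradiction.

\subsection{Proof of Theorem \ref{main}: the mass ratio along a neck}
A neck may extend over arbitrarily many scales, so the errors in \eqref{almost} could add up. The next lemma shows that this happens only on a small part of the spine.

\begin{lemma}\label{creep}
Assume that $B=B_r(x)$ satisfies (i), and let $\vartheta\in(0,1)$. If $\e$ is small in terms of $\vartheta$, the stopping cubes with $\Theta^*(B^Q)>\Theta^*(B)+\vartheta$ satisfy
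\[
\sum(nr_Q)^\ell\le\vartheta r^\ell .
\]
\end{lemma}

\begin{proof}
Let $Q$ be such a cube. Choose a point $p$, at distance at most $2nr_Q$ from the center of $B^Q$, such that $\Theta(p,Lnr_Q)>\Theta^*(B)+\vartheta$. Since $B^Q$ is a sub-ball of $B$, we have $\Theta(p,Lr)\le\Theta^*(B)$.

Fix $y\in Q$. By \eqref{lip}, there is $C_2=C_2(n,d)$ such that
\[
W(y,t)\cup\{(z(y,t),y)\}\subseteq B_{C_2t}(p)
\]
for every scale $t\in[2r_Q,r_0]$. Put $g(t):=\Theta(p,2C_2t)$. Choose a closed interval
\[
I\subseteq\big[\Theta^*(B)+\vartheta/4,\ \Theta^*(B)+3\vartheta/4\big]
\]
of length $\vartheta/8$, at distance at least $\vartheta/16$ from $\Z$.

As $2C_2t$ decreases from about $Lr$ to about $Lnr_Q$, the values $g(t)$ cross $I$ upwards. By \eqref{almost}, each step increases $g$ by at most $\omega(\e)$. All but a bounded number of these scales lie in $[2r_Q,r_0]$. Hence there are at least $m(\e)$ scales $t\in[2r_Q,r_0]$ with
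\begin{equation}\label{rise}
g(t)\in I\qquad\text{and}\qquad g(t/2)\ge g(t),
\end{equation}
where $m(\e)\to\infty$ as $\e\to0$.

We claim that \eqref{rise} implies $\kappa(y,t)\ge c(\vartheta)>0$, provided $\e$ is small. Suppose not. Take a sequence with $\e_j\to0$ and $\kappa(y,t)\to0$, keeping $\delta$ fixed. Translate $p$ to the origin and rescale by $t$. We may assume that the number $k$ of sheets is constant. By \eqref{rise}, the limit coincides in $B_{2C_2}$ with a cone $N\in\CC$ whose density $\theta$ is not an integer. By Lemma \ref{necks}(ii), $\theta<k+1$.

The sheets of $W(y,t)$ converge to pieces of $k$ distinct affine $d$-planes $P'_m$, and these pieces lie in $N$. Each set $P'_m\setminus\sing N$ is connected, because $\dim\sing N\le d-2$. Since the regular part of $N$ is real analytic, it follows that $P'_m\subseteq N$. Subtracting these planes from the varifold of $N$ leaves a stationary integral varifold whose mass ratio at infinity is $\theta-k<1$. By the monotonicity formula, this varifold is zero. Thus $\theta=k$, a contradiction. The claim is proved.

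We conclude that $K\ge c(\vartheta)m(\e)$ on each of the cubes under consideration. The lemma now follows from \eqref{carleson}.
\end{proof}

\subsection{Proof of Theorem \ref{main}: decomposition of a ball}

\begin{proposition}\label{step}
There is $C_*=C_*(n,d)$ with the following property. Let $\vartheta\in(0,\gamma)$, and let $\e$ be small in terms of $\vartheta$. Then every ball $B=B_r(x)$ has countably many sub-balls $B_i$, with radii $r_i$, and a set $G_B$ such that:
\begin{itemize}
\item[(1)] $G_B$ is empty or is the graph of a Lipschitz function $f$ as in Section \ref{sec:neck};
\item[(2)] the set $(M\cap B)\setminus(G_B\cup\bigcup_iB_i)$ is regular, and the integral of $|A|^2$ over it is at most $C_*r^\ell$;
\item[(3)] for $0<s\le r$, the set $S_s\cap B$ is covered by the balls $B_i$ with $r_i\ge s$, together with at most $C_*(r/s)^\ell$ balls of radius $s$;
\item[(4)] the indices split into three classes $I_1,I_2,I_3$, with
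\begin{align*}
&\textstyle\sum_{I_1}r_i^\ell\le C_*r^\ell,&&\Theta^*(B_i)\le\Theta^*(B)-\gamma/2\quad\text{for }i\in I_1,\\
&\textstyle\sum_{I_2}r_i^\ell\le r^\ell/2,&&\Theta^*(B_i)\le\Theta^*(B)+\vartheta\quad\text{for }i\in I_2,\\
&\textstyle\sum_{I_3}r_i^\ell\le\vartheta r^\ell.&&
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $B$ satisfies (ii) of Lemma \ref{dichotomy}. We take the balls given there and $G_B=\emptyset$. Properties (2) and (3) follow from Lemma \ref{mass} and the lower bounds on $\varrho$ and $r_i$. Property (4) follows from \eqref{almost}, with $I_3=\emptyset$.

Suppose now that $B$ satisfies (i). Let $G_B$ be the graph of $f$. We treat the stopping cubes as follows.
\begin{itemize}
\item If $\Theta^*(B^Q)>\Theta^*(B)+\vartheta/2$, we put $B^Q$ in $I_3$.
\item If $Q$ is any other tilted cube, we put $B^Q$ in $I_2$.
\item If $Q$ is any other broken cube, we use \eqref{broken} and replace $B^Q$ by its sub-balls from (ii), discarding those which miss $B$. A sub-ball goes in $I_1$ if its value of $\Theta^*$ is at most $\Theta^*(B^Q)-\gamma$, and in $I_2$ otherwise.
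\end{itemize}

The bound for $I_3$ follows from Lemma \ref{creep}, and the bounds for $I_1$ from \eqref{sumstop}. In $I_2$, the tilted cubes contribute at most $r^\ell/4$, by the choice of $\delta$. The broken cubes contribute at most $r^\ell/4$, by (ii) and \eqref{sumstop}. The bound on $\Theta^*$ in $I_2$ follows from \eqref{almost}. This proves (4).

To prove (2), we use (C1)--(C3). The points which satisfy (C1) at a cube $Q\in\TT$ are regular. By (W1) and Lemma \ref{mass}, they contribute at most
\[
Cr_Q^\ell\inf_{y\in Q}\kappa(y,r_Q)^2\le C\int_Q\kappa(y,r_Q)\,dy .
\]
By \eqref{carleson}, the sum over $Q$ is at most $Cr^\ell$. In each ball $B^Q$ which was replaced, we have $\varrho\ge\rho nr_Q$ outside the sub-balls. These parts contribute at most $C\sum r_Q^\ell\le Cr^\ell$.

To prove (3), let $s'$ be a scale with $C_3s\le s'<2C_3s$, where $C_3=C_3(n,d)$ is large. If $s'>r_0$, the statement is trivial. Otherwise let $p\in S_s\cap B$. By (W1), alternative (C1) cannot hold for $p$ at a cube of side at least $s'$. So there are two possibilities.

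The first is that $p\in B^Q$ for a stopping cube with $r_Q\ge s'$. Then $p$ lies in one of the balls $B_i$, and that ball has $r_i\ge\rho nr_Q\ge s$. The second is that $p$ is within distance $Cs'$ of $(z_Q,y_Q)$, for some $Q\in\TT$ of side $s'$. There are at most $(r_0/s')^\ell$ such cubes. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{main}: Minkowski bound, rectifiability and curvature}
Choose $a>0$, and then $\vartheta\in(0,\gamma)$, such that
\[
C_*e^{-a\gamma/2}\le\tfrac18,\qquad e^{a\vartheta}\le\tfrac54,\qquad\vartheta e^{a\Lambda}\le\tfrac18 .
\]
Finally fix $\e$ as in Proposition \ref{step}. All these constants depend only on $n$ and $d$.

For a ball $B$ of radius $r$, set $\Phi(B):=r^\ell e^{a\Theta^*(B)}$. By Proposition \ref{step}(4),
\begin{equation}\label{contract}
\sum_i\Phi(B_i)\le\Big(\frac18+\frac58+\frac18\Big)\Phi(B)=\frac78\,\Phi(B).
\end{equation}

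Cover $B_1$ by a family $\mathcal B_0$ of at most $C\e^{-n}$ balls of radius $\e$ centered in $B_1$. Let $\mathcal B_{j+1}$ consist of all the sub-balls which Proposition \ref{step} assigns to the balls of $\mathcal B_j$. The balls of $\mathcal B_j$ have radii $r_B\le4^{-j}\e$ and centers in $B_2$. By \eqref{contract},
\begin{equation}\label{total}
\sum_{B\in\mathcal B_j}r_B^\ell\le C(7/8)^j .
\end{equation}
In particular, the set $E:=\bigcap_j\bigcup_{B\in\mathcal B_j}B$ is $\H^\ell$-negligible.

Let $s\le\e$. We apply (3) repeatedly, until no ball of radius at least $s$ is left. By \eqref{total}, this covers $S_s\cap B_1$ by at most
\[
C_*\sum_j\sum_{B\in\mathcal B_j}(r_B/s)^\ell\le Cs^{-\ell}
\]
balls of radius $s$. The case $s>\e$ is trivial, so (a) holds.

By (2), we have
\begin{equation}\label{singcover}
\sing M\cap B_1\subseteq E\cup\bigcup_j\bigcup_{B\in\mathcal B_j}G_B .
\end{equation}
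Together with (1), this proves (b) in $B_1$, and hence in $B_4$ by rescaling. The set on the right of \eqref{singcover} is $\H^d$-negligible. Summing the bounds in (2) and using \eqref{total}, we obtain (c).

\subsection{Proof of Theorem \ref{main}: tangent cones}
In this last step $F$ and $T$ are fixed. By \eqref{singcover} and rescaling, it suffices to consider one tree as in Section \ref{sec:neck}, and to prove (d) at $p=(f(y),y)$ for a.e. $y\in\Gamma$.

Extend $f$ to a Lipschitz function on $\R^\ell$. Almost every $y\in\Gamma$ has the following properties: it is a density point of $\Gamma$, the function $f$ is differentiable at $y$, $K(y)<\infty$, and
\begin{equation}\label{tail}
\lim_{r\to0}\ r^{-\ell}\int_{|y'-y|\le Rr}\kappa(y',tr)\,dy'=0\qquad\text{for all }R\in\mathbb N,\ t\in2^{\Z},
\end{equation}
where $r$ runs over the scales. To see \eqref{tail}, note that the sum over $r$ of these quantities is integrable in $y$, by Fubini's theorem and \eqref{carleson}.

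Fix such a point $y$, and let $V:=\{(Df(y)v,v):v\in\R^\ell\}$. By (W2), (W3) and $K(y)<\infty$, the tangent planes of the $k$ sheets of $W(y,r)$ converge, as $r\to0$, to distinct planes $P_1,\dots,P_k$.

Let $r_j\to0$ be scales such that $M_{p,r_j}$ converges, locally in the Hausdorff sense, to a closed set $N$. Let $q=(z,v)\in N\setminus V$, and choose $t\in2^\Z$ with $t\le|z-Df(y)v|<2t$. By \eqref{tail} and the density property, there are $y_j\in\Gamma$ with
\[
(y_j-y)/r_j\to v,\qquad\kappa(y_j,tr_j)\to0 .
\]
By \eqref{fz}, in a fixed neighborhood of $q$ the set $M_{p,r_j}$ coincides with the rescaled set $W(y_j,tr_j)$. The sheets of the latter are uniformly separated, and their curvature tends to zero. Thus $N\setminus V$ is an embedded submanifold with $A\equiv0$, and the convergence is $C^2$ with multiplicity one away from $V$.

Each component of $N\setminus V$ is open and closed in $P\setminus V$, for some affine $d$-plane $P$. Since $P\setminus V$ is connected, the component equals $P\setminus V$. Two different such planes can meet only inside $V$.

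We check that each such $P$ contains $V$. Take $q=(z,v)\in P\setminus V$ and $t$ as above. Let $v'$ be close to $v$, and choose $y'_j\in\Gamma$ with $(y'_j-y)/r_j\to v'$. Then $q$ is a limit of points on a sheet of the rescaled set $W(y'_j,tr_j)$. By (W3), this sheet is joined to sheets at the scales $2^{-i}tr_j$, for every $i$. In the limit, these chains of sheets are connected subsets of $N\setminus V$, so they lie in $P$. They approach $(Df(y)v',v')$ as $i\to\infty$. Hence $P$ contains an open subset of $V$, and so all of $V$.

It follows that each $P$ is the limit of one of the rescaled sheets of $W(y,r_j)$, and that every sheet arises in this way. Therefore
\[
N=P_1\cup\dots\cup P_k,
\]
and these planes meet pairwise exactly in $V$. By the upper bound in Lemma \ref{mass}, no mass concentrates on $V$. So $\H^d\res M_{p,r_j}\rightharpoonup\H^d\res N$.

The limit does not depend on the sequence of scales. Since it is a cone, the convergence holds as $r\to0$ through all positive values. This proves (d), and completes the proof of Theorem \ref{main}.\qed

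\end{document}
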